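\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand\C{\mathbb C}\newcommand\Z{\mathbb Z}\newcommand\R{\mathbb R}
\newcommand\PP{\mathbb P}\newcommand\KK{\mathbb K}\newcommand\cO{\mathcal O}
\newcommand\bq{\mathbf q}\newcommand\bd{\mathbf d}\newcommand\bb{\mathbf b}
\newcommand\sg{\mathsf g}\newcommand\sx{\mathsf x}\newcommand\sF{\mathsf F}\newcommand\se{\mathsf e}
\newcommand\Pic{\operatorname{Pic}}\newcommand\val{\operatorname{val}}\newcommand\rk{\operatorname{rk}}
\newcommand\Tr{\operatorname{Tr}}\newcommand\JK{\operatorname{JK}}

\title[Quantum cohomology and maximal contact curves]{Quantum cohomology of moduli of one-dimensional sheaves on del Pezzo surfaces and maximal contact rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

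\begin{document}

\begin{abstract}
Let $M$ be a fine moduli space of one-dimensional sheaves of ample class $\beta$ on a del Pezzo surface of degree at least $3$. The Novikov parameters of $M$ are the periods of a second del Pezzo surface $S^\vee$ with an anticanonical Tate curve $E$. For primitive $\beta$, we prove that the Proj of the small quantum cohomology of $M$ is the moduli scheme of rational curves of class $\beta$ on $S^\vee$ with maximal contact with $E$ at a given point. For divisible $\beta$, we construct a closed embedding of the first scheme in the second.

The numerical correspondence between sheaves and maximal contact curves thus comes from an isomorphism of schemes. We deduce an explicit presentation of the quantum cohomology of $M$, and its semisimplicity when $\beta$ meets a line once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Sheaves and maximal contact curves}
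Let $S$ be a complex del Pezzo surface with $K_S^2\ge 3$. Let $\beta$ be an ample class of arithmetic genus at least $1$, and put $w=-K_S\cdot\beta$. We write rank zero classes in $K_0(S)$ as pairs $(c_1,\chi)$. Fix $\chi$ such that $\gamma=(\beta,\chi)$ is primitive, and a generic polarization $H$. The moduli space $M$ of stable sheaves of class $\gamma$ is smooth and projective, and tautological classes generate its cohomology \cite{Mar}. We have $c_1(M)=wh$, where $h$ is pulled back from the hyperplane class by the support map $M\to|\beta|$.

Choi, van Garrel, Katz and Takahashi \cite{CGKT} conjecture that $e(M)/w$ counts the rational curves of class $\beta$ meeting a smooth anticanonical curve only at a given primitive point. For $\PP^2$, Bousseau \cite{Bou} proved this, with a refinement involving the Betti numbers of $M$. Through that refinement, Bousseau, Fan, Guo and Wu \cite{BFGW} turn their results on $(\PP^2,E)$ into results on the Nekrasov--Shatashvili limit. These correspondences compare numbers. Our aim is to recover the curves themselves from $M$.

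\subsection{The dual log Calabi--Yau surface}\label{sec:dual}
A curve in $M$ has a class $\bd\in K_0(S)/\Z\gamma$, the push-forward to $S$ of the corresponding family of sheaves. The rank of $\bd$ is the degree of $h$.

Choose a generic rational divisor $B$ close to $-\chi H/(H\cdot\beta)$, with $B\cdot\beta=-\chi$, and set $\theta_B(D,\chi')=-\chi'-B\cdot D$. Stability means that $\theta_B>0$ on nonzero proper subsheaves. Let $\xi$ be a character of the rank zero part of $K_0(S)/\Z\gamma$ whose values on a basis are algebraically independent complex numbers. Let $\KK=\C((Q^{1/N_0}))$, with $N_0$ sufficiently divisible, and let $R$ be its valuation ring. We take the Novikov variables
\[
\bq^{\bd}=\xi(\bd)\,Q^{\theta_B(\bd)}\quad(\rk\bd=0),\qquad \bq^{[\cO_S]}=c .
\]
The small quantum cohomology $QH(M)=H^*(M)\otimes\KK[c]$ is graded by complex degree, with $\deg c=w$. Put
\[
q=\bq^{-(0,1)},\qquad \rho(D)=(-1)^{D\cdot\beta}\bq^{-(D,0)},\qquad E=\mathbb G_m/q^{\Z},\qquad p=1\in E .
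\]
To $D\in\Pic S$ we attach the line bundle on $E$ whose sections are the functions with $f(qy)=\rho(D)^{-1}y^{K_S\cdot D}f(y)$. Let $S^\vee$ be the del Pezzo surface over $\KK$, marked by $\Pic S$ and with anticanonical curve $E$, for which this is the restriction map $\Pic S^\vee\to\Pic E$. Then $\cO(\beta)|_E=\cO(wp)$, and no effective class of smaller positive degree restricts to a multiple of $p$.

Let $T$ be the moduli scheme of maps $f\colon\PP^1\to S^\vee$ of class $\beta$ with $f(\infty)=p$ and $f^*E=w\cdot\infty$. It is finite over $\KK$, because $S^\vee\setminus E$ carries a nonzero logarithmic $2$-form. Let $\widetilde T\to T$ be the $\mathbb G_m$-torsor of nonzero tangent vectors at $\infty$.

\subsection{Quantum cohomology of $M$}

\begin{thm}\label{thm:main}
There is a surjection of graded $\KK$-algebras
\[
\cO(\widetilde T)\longrightarrow QH(M)[c^{-1}].
\]
If $\beta$ is primitive, it is an isomorphism, and so $\operatorname{Proj}QH(M)\cong T$.
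\end{thm}

For divisible $\beta$ we obtain only the inequality $\operatorname{length}T\ge e(M)/w$. The surjection is an isomorphism exactly when equality holds, as predicted in \cite{CGKT}. We do not treat surfaces of degree $1$ or $2$.

To make the theorem explicit, let $\sx_i$ be generators of the Cox ring of $S^\vee$, of classes $D_i$. Let $\sF$ be the equation of $E$, and let $\hat p$ be a lift of $p$ to the universal torsor. Number the generators so that $\sx_1(\hat p)\neq0$, and put
\[
Z_i(t)=\sx_i(\hat p)\,t^{\beta\cdot D_i}+\sum_{j=1}^{\beta\cdot D_i}z_{ij}\,t^{\beta\cdot D_i-j},\qquad \deg z_{ij}=j,\qquad z_{11}=0 .
\]

\begin{cor}\label{cor:pres}
For primitive $\beta$, the algebra $QH(M)[c^{-1}]$ is the quotient of $\KK[c^{\pm1}][z_{ij}]$ by the following conditions: the $Z_i(t)$ satisfy the relations of the Cox ring, and
\[
\sF(Z(t))=c
\]
identically in $t$.
\end{cor}

For $\PP^1\times\PP^1$ this is a single equation of bidegree $(2,2)$ in four polynomials. In general, $\widetilde T$ is pulled back from the moduli space of triples $(S^\vee,E,p)$. This space is open in $\operatorname{Hom}(\Pic S/\Z\beta,\mathcal E)$, with $\mathcal E$ the universal elliptic curve, and involves neither $\chi$ nor $H$. So the quantum cohomology rings for all $\chi$ and $H$ are expansions of one modular family. The Betti numbers of $M$ form the numerator of the Hilbert series of a homogeneous coordinate ring of $T$.

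\begin{thm}\label{thm:ss}
If $\beta\cdot\ell=1$ for some line $\ell\subset S$, then $QH(M)\otimes_{\KK[c]}\KK(c)$ is semisimple.
\end{thm}

\subsection{Method and earlier work}
We present $M$ as a quiver moduli space, depending on a large twist $m$. We show that the quantum Chern polynomials satisfy Bethe equations, and build from them $27$ series indexed by the lines of a cubic surface. As $m\to\infty$, these series become the Cox coordinates of a rational curve.

Several ideas are borrowed. Benini, Park and Zhao \cite{BPZ} observed that quantum Chern polynomials of quivers behave as cluster variables. Residue formulae for quasimaps go back to the toric case \cite{SV}; see \cite{Ont} for quotients of linear spaces. Lemma \ref{lem:flow} adapts the attractor flow \cite{AB} and the dimension count of \cite{BMP,BDLP}. Our series are classical limits of orbifold versions of Nekrasov's $qq$-characters \cite{Nek}. Their identities are analogous to the description of the $q$-Painlev\'e VI monodromy manifold as an affine del Pezzo surface \cite{JR,RS}.

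\subsection{Outline of the paper}
Section \ref{sec:quiver} gives the quiver description of $M$, and Section \ref{sec:bethe} the Bethe equations. Section \ref{sec:part} studies the $27$ series. Theorems \ref{thm:main} and \ref{thm:ss} are proved in Section \ref{sec:end}. Throughout, $C$ denotes a positive constant independent of $m$.

\section{Quiver description}\label{sec:quiver}

\subsection{Reduction to an orbifold cubic surface}
If $K_S^2>3$, blow up general points to get a cubic surface. Extend $\xi$, and extend $B$ so that $B\cdot\se$ is small and negative for each exceptional curve $\se$. Pull-backs of stable sheaves are stable. Conversely, a stable sheaf of the pulled back class receives no map from $\cO_\se$ and has no map to $\cO_\se(-1)$, so it is a pull-back \cite{NY}. The dual surface gets blown up at points of $E\setminus\{p\}$, which does not change $T$. From now on $S$ is a cubic surface and $\beta$ is nef and big.

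Let $X=[\PP^2/(\Z/3)]$, where the coordinates $z_1,z_2,z_3$ have distinct weights. Let $\sg_k\in G:=\Pic X/\Z K_X\cong(\Z/3)^2$ be the class of $D_k=\{z_k=0\}$. Each $g\in G$ is represented by a line bundle $L_g$ of degree $a(g)\in\{0,1,2\}$. We call $g$ a \emph{color} and $a(g)$ its \emph{block}.

By the McKay correspondence, the $L_g$ form a full strong exceptional collection of line bundles on a weak del Pezzo cubic surface. It deforms to smooth cubic surfaces, which identifies $K_0(X)$ with $K_0(S)$. In $\Pic S/\Z K_S\cong E_6^*$, the classes $c_1(L_g)$ form three orthogonal concentric equilateral triangles. This is a Delaunay cell, and all Delaunay cells are equivalent under the Weyl group and translations \cite{CS}. After changing the marking and tensoring by a line bundle, we may therefore assume
\begin{equation}\label{eq:simplex}
B\equiv\sum_g y_g\,c_1(L_g)\pmod{\R K_S},\qquad y_g>0,\quad \sum_g y_g=1 .
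\end{equation}
On classes of rank and degree zero, we then have $-\theta_B(\alpha)=\sum y_g\chi(\alpha\otimes L_g)$. In particular $\theta_B<0$ on nonzero zero-dimensional sheaves on $X$.

Stability is now Simpson stability for modules over $\mathcal End(\bigoplus L_g^{\oplus N_0y_g})$ on the anticanonical models. The relative moduli space is projective \cite{Sim}, and smooth since $\operatorname{Ext}^2(F,F)=0$. By deformation invariance, we may take $M$ to be the moduli space of stable sheaves on $X$.

\subsection{Subrepresentations}
A \emph{representation} is a finite-dimensional $G$-graded $\C[z_1,z_2,z_3]$-module. The underlying quiver has $27$ arrows $g\to g+\sg_k$, and the relations come from a cubic potential. Arrows from block $2$ to block $0$ are \emph{return arrows}.

For $m\gg0$ put $V(F)_g=H^0(F\otimes L_g\otimes K_X^{-m})$, with return arrows zero. The derived version of this functor identifies $K_0(X)$ with $\Z^G$, whose basis we denote by $[g]$. The class of a point is $\delta=(1,\dots,1)$, and $\gamma$ becomes a vector $n$.

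For $\alpha\in\Z^G$, let $\alpha_0,\alpha_1,\alpha_2$ be the block sums, and put $d_1=\alpha_1-\alpha_0$ and $d_2=\alpha_2-\alpha_1$. Then $\rk\alpha=d_2-d_1$, $n_a=n_0+aw$ and $n_0=3wm+O(1)$. Set
\[
\mu_1=n_0d_1-w\alpha_0,\qquad \mu_2=n_1d_2-w\alpha_1=\mu_1+n_1\rk .
\]
On rank zero classes, $\mu_1/3w$ is independent of $m$, vanishes on $\gamma$, and equals $-1$ on $\delta$. So there is a linear form $\varphi$ on $\Z^G$, independent of $m$ and vanishing on $\delta$, such that
\[
\theta^r:=\frac{r\mu_1+(1-r)\mu_2}{3w}+\varphi=\theta_B+\nu_r\rk .
\]
Here we set $\theta_B(\cO)=0$. We write $\theta_-,\nu_-$ for $r=1/3$ and $\theta_+,\nu_+$ for $r=1/4$. Both $\nu_-$ and $\nu_+-\nu_-$ tend to $+\infty$ with $m$.

\begin{lem}\label{lem:sub}
Let $F$ be a pure one-dimensional sheaf on $X$, and let $V'\subset V(F)$ be a subrepresentation of class $\alpha$. Then $d_i\ge0$ and $|\varphi(\alpha)|\le C(d_1+d_2)$. If $F\in M$ and $m\gg0$, then $\mu_i\ge-C$ and $d_i\le C+\mu_i/m$. If moreover $\mu_1,\mu_2\le m$, then $V'=V(F')$ for a subsheaf $F'$ of class $\alpha$.
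\end{lem}

\begin{proof}
Filter $F$ so that two of the $z_k$ are injective on each graded piece. On each piece of $V'$, the dimension does not decrease along arrows of these two types, and it increases by at most $d_1+d_2$. These arrows connect $G$. Since $\varphi(\delta)=0$, the first claim follows.

Forget the $\Z/3$-action, and project from a point outside the support of $F$. Then $F$ becomes a bundle of rank $w$ on $\PP^1$, in a bounded family. Let the block $V'_0$ generate a subsheaf of rank $e$, so that $\alpha_0\le e(3m+C)$. Restricting to a general point of $\PP^1$ shows that the products of $V'_0$ with the pencil span at least $\alpha_0+e$ dimensions. Hence $d_1\ge e$ and $\mu_1\ge n_0(d_1-e)-C$. The same argument applies to $\mu_2$. This gives the two estimates.

If $\mu_1,\mu_2\le m$, then $\rk\alpha=0$ and $d_1=d_2=e$. So the pencil generates $V'$ from $V_0'$. The subsheaf generated by $V'_0$ is then preserved by all linear forms, and comes from some $F^\sharp\subset F$. The three blocks of $V(F^\sharp)/V'$ have equal dimension, and a general member of the pencil maps each onto the next. This quotient therefore corresponds to a zero-dimensional quotient of $F^\sharp$. Take $F'$ to be the kernel.
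\end{proof}

\subsection{Stable representations}

\begin{prop}\label{prop:quiver}
Fix $N$. For $m\gg0$ and $\frac14\le r\le\frac13$, the following hold.
\begin{enumerate}
\item For $F\in M$, every nonzero proper subrepresentation of $V(F)$ has $\theta^r>0$. Those with $\theta^r\le N$ come from subsheaves.
\item Every $\theta^r$-semistable representation of class $n$ is $V(F)$ for some $F\in M$.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma \ref{lem:sub} gives $\theta^r\ge(\mu_1+\mu_2)/C-C$ on subrepresentations, and (1) follows.

For (2), view the representation $V$ as graded by blocks only. Take its Harder--Narasimhan filtration for the slope $(\theta^r-\varphi)/\dim$, with the smallest slope first. The filtration is canonical, hence $G$-graded. Semistability bounds its extreme slopes by $C$ in absolute value. So each stable constituent $W$, whose block sums we denote by $\alpha_a$, satisfies
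\begin{equation}\label{eq:slope}
|rd_1+(1-r)d_2|\le C\dim W/m .
\end{equation}

Cubic monomials act on $W$ by scalars. If one of them is nonzero, $W$ is a point of the total space of $K_{\PP^2}$. Otherwise, the image of the return arrows generates a subrepresentation in blocks $0$ and $1$. It would destabilize $W$, so the return arrows vanish. This argument applies to any return arrows put on $W$, so $\operatorname{Ext}^2_{\PP^2}(W,W)=0$. With $e=(d_1+d_2)/2$, the inequality $\chi(W,W)\le1$ reads
\[
e^2\ge 2\alpha_1\rk W+\tfrac54(\rk W)^2-1 .
\]
If $\rk W>0$, the left side of \eqref{eq:slope} is then at least $|e|/2\ge\sqrt{\dim W}/C$. This is impossible since $\dim W\le Cm$. The ranks add up to zero, so they all vanish.

By \eqref{eq:slope}, the sum of the $|e|$ is bounded, and $\dim W\ge m/C$ when $e\ne0$. Stable representations of the Beilinson quiver are Bridgeland stable, and the walls for rank zero classes of bounded degree have bounded radius \cite{ABCH,LZ}. Hence $W$ is a stable one-dimensional sheaf if $e>0$, a point if $e=0$, and a shifted one-dimensional sheaf if $e<0$. Its slope increases with $e/\alpha_1$.

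The constituents with $e<0$ thus form a subrepresentation. On it, $\varphi$ is bounded, by Lemma \ref{lem:sub} applied to a large twist. If it is nonzero, then $\theta^r-\varphi\le-n_0/3w$ on it. So it is zero. The constituents with $e=0$ then form a zero-dimensional subobject, which is zero by \eqref{eq:simplex}.

So $V$ comes from a pure sheaf on the total space of $K_X$. Semistable one-dimensional sheaves on this space lie on $X$, as $-K_X$ is ample. The maximal destabilizing subsheaf has slope bounded below. For $m\gg0$ it gives a subrepresentation of the same class, so it is the whole sheaf.
\end{proof}

We fix $\theta$ close to some $\theta^r$, with $\theta(n)=0$ and $\theta(\alpha)\ne0$ for $0<\alpha<n$.

\section{Bethe equations}\label{sec:bethe}

\subsection{Quasimaps}
By Proposition \ref{prop:quiver}, $M$ is the GIT quotient of the zero locus of the relations in the space of non-return arrows. The relations are transverse along the stable locus. We use quasimaps \cite{CKM} to this quotient, with the obstruction theory of a zero locus as in \cite[\S3]{KO}.

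The class of a quasimap from $\PP^1$ is a sum of classes of subrepresentations of points of $M$. Hence its Novikov monomial lies in
\[
\Lambda=R[u,v],\qquad u=cQ^{-\nu_-},\quad v=c^{-1}Q^{\nu_+}.
\]
Fix a universal sheaf. Let $\sigma_i$, $i\in I$, be the Chern roots of the universal representation, so that $I$ has $n_g$ elements of color $g$. For a polynomial $f$ symmetric in each color, let $\Tr f$ be the generating series of the integrals of $f$ over quasimaps from a fixed $\PP^1$.

We use two facts. First, inserting $f$ at $0$ and evaluating at a relative point $\infty$ defines a class $\kappa_0(f)\in H^*(M)\otimes\Lambda$ which deforms $f|_M$. By the degeneration formula, $\kappa_0$ is a homomorphism to the quasimap quantum ring, and $\Tr(ff')=(\kappa_0f,\kappa_0f')$; see \cite{PSZ}.

Second, by Zhou's wall-crossing theorem \cite[Theorem 1.12.2]{Zhou}, the genus zero quasimap potential is the descendant Gromov--Witten potential shifted by the nonnegative part of the $I$-function. By \cite{Giv}, the quasimap ring is then isomorphic to the big quantum ring $QH_\tau$ at the mirror point $\tau$, through a graded deformation of the identity.

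Zhou states his theorem for local complete intersections, and our zero locus need not be one at unstable points. That hypothesis serves to provide a perfect obstruction theory. Here the complex given by the group, the arrows and the relations provides one, since its last map is onto away from the base points. Nesterov \cite{Nes} applies Zhou's proof to moduli of sheaves in the same way.

We obtain a surjection $\kappa$ from symmetric polynomials onto $QH_\tau$, whose kernel is the radical of $\Tr(ff')$. By homogeneity, $\tau=\tau_0+\sum_{j\ge1}v^j\tau_j$ with $\tau_j\in H^*(M)\otimes R$ and $\tau_0\in H^2(M)\otimes R$.

\begin{lem}\label{lem:mirror}
Fix $N$. For $m\gg0$, the class $\tau_0$ is a multiple of $h$ modulo $Q^N$.
\end{lem}

\begin{proof}
Modulo $(u,v)$, the $I$-function is $I_0(1+\tau_0/\hbar+\cdots)$. Its coefficient of a rank zero class with $\theta_B\le N$ is an integral over chains of subrepresentations. A member of negative rank would have $\theta_-\ge\nu_+-\nu_->N$. So all members have rank zero, and they come from subsheaves by Proposition \ref{prop:quiver}. By openness this remains true on nearby smooth cubic surfaces, where we may compute.

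Return to the surface on which $\beta$ is ample. Let $U\subset|\beta|$ be the set of smooth curves avoiding the blown up points. Over $U$, the chains are nested effective divisors on the support. The $K$-theory class of their obstruction theory does not depend on the line bundle on the support. So over $U$ the $I$-function is pulled back from $U$, and $\tau_0$ restricts to zero.

Non-integral curves have codimension at least $2$ in $|\beta|$, by the Kronecker--Castelnuovo theorem. The support map is equidimensional \cite{Yuan}, with irreducible fibers over integral curves. So every divisor lying over $|\beta|\setminus U$ has class proportional to $h$.
\end{proof}

\subsection{The residue formula}
Put
\[
P_g(t)=\prod_{i\text{ of color }g}(t-\sigma_i),\qquad \Pi_a=\prod_{a(g)=a}P_g,\qquad x_g=s^{[g]}\frac{\Pi_{a(g)-1}}{\Pi_{a(g)+1}},
\]
where $s^\alpha=(-1)^{\chi(\alpha,\gamma)}\bq^{-\alpha}$ and blocks are read modulo $3$. Thus $s^\delta=q$ and $s^{(D,0)}=\rho(D)$.

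Write $i\to j$ if the block of $j$ follows that of $i$. For $\bb\in\Z^I/\Z(1,\dots,1)$, let $\tilde b_i=b_i+\frac23a(i)$ and
\[
\omega_{\bb}=\prod_{i\to j}(\sigma_j-\sigma_i)^{-(\tilde b_j-\tilde b_i+1/3)} .
\]
Along a pole we have $\tilde b_j>\tilde b_i$, so the poles form no oriented cycle. With multiplicities, they are the weights of a projective toric quotient with stability $\theta$. Let $\JK^\theta(f\omega_\bb)$ be the integral of the numerator of $f\omega_\bb$ over this quotient. Let $\Delta$ be the product of the nine Vandermonde determinants.

\begin{lem}\label{lem:trace}
Up to a nonzero constant,
\[
\Tr f=\sum_{\bb}\JK^\theta\Big(f\Delta^2\omega_0\prod_i\big(-x_{g(i)}(\sigma_i)\big)^{-b_i}\Big).
\]
\end{lem}

\begin{proof}
Consider $\theta$-stable quasimaps for the full quiver without relations, with the return arrows twisted by $\omega_{\PP^1}$. Their moduli space is proper, because traces of oriented cycles are sections of negative line bundles. The potential defines a cosection. By Proposition \ref{prop:quiver}(2), it degenerates exactly along quasimaps to $M$. By \cite{KL} and \cite[Theorem 1.2]{KO}, integrals of $f$ over the two spaces agree, up to the sign given by the virtual rank of the return arrows.

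The twisted space is cut out of the untwisted one by the vanishing of the return arrows at two points. We abelianize the untwisted integral as in \cite{Webb,Ont}, working equivariantly for the scaling of the return arrows so that the fixed loci are compact. The result is a sum over $\bb$ of the terms $\JK^\theta(f\Delta^2\omega_\bb)$, with a sign $(-1)^{n_g-1}$ for each unit of degree in color $g$. Including both signs and the Novikov variable, raising $b_i$ by one multiplies the integrand by $-1/x_{g(i)}(\sigma_i)$.
\end{proof}

The hyperplanes $\sigma_i=\sigma_j$ do form oriented cycles, so $\JK^\theta$ is not a priori compatible with linear relations between different integrands.

\begin{lem}\label{lem:flow}
There is a linear functional $\Gamma$ on rational functions with poles along the $\sigma_i=\sigma_j$, such that $\JK^\theta(f\Delta^2\omega_\bb)=\Gamma(f\Delta^2\omega_\bb)$ for all $\bb$ and all polynomials $f$.
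\end{lem}

\begin{proof}
We prove this by induction for all $J\subset I$ whose class $\alpha$ has unequal block sums, and for very general $\theta\in\R^J$ of sum zero. If $J$ lies in one block, the quotient is empty or a point, and the claim is clear. Otherwise $c_J=\sum_{i\to j}(\sigma_j-\sigma_i)$ is nonzero, and we follow the ray $\theta-yc_J$, $y\ge0$.

Suppose that the quotient is nonempty for $y\gg0$. Then $-c_J$ is a nonnegative combination of poles, so $-c_J(\tilde\bb)>0$. The form $\Delta^2\omega_\bb\,d\sigma$ is homogeneous of degree
\[
\frac16\sum_{g,k}(\alpha_{g+\sg_k}-\alpha_g)^2-1-c_J(\tilde\bb).
\]
The first term is at least $1$, since the graph $K_{3,3,3}$ is $6$-edge-connected. So the degree is positive, and the integral vanishes for $y\gg0$.

Hence $\JK^\theta$ is the sum of the jumps along the ray. At a wall $J=J'\sqcup J''$, the jump is computed as follows \cite{GK}. Expand for a large relative position of $J'$ and $J''$, apply the functionals of $J'$ and $J''$, and take the residue in the relative position. The sign depends only on the direction of crossing. The wall is crossed only if $c_J(J')\ne0$, which forces both parts to have unequal block sums. The factors linking $J'$ to $J''$ expand into polynomials in the internal variables. So the induction hypothesis applies.
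\end{proof}

\subsection{Separation of the roots}

\begin{lem}\label{lem:tree}
Let $\sigma_i$ be distinct integral elements of a valued field, and suppose that the elements $s_i=-\Pi_{a(i)+1}(\sigma_i)/\Pi_{a(i)-1}(\sigma_i)$ are units. Suppose that their residues $\bar s^{[g]}$ depend only on the color, and that $\bar s^\alpha\ne\pm1$ for all $\alpha\ne0$ with equal block sums. Then roots of different colors have different residues.
\end{lem}

\begin{proof}
Consider the tree of discs spanned by the roots and the unit disc. Define $x_g$ using any lift of $\bar s^{[g]}$. Let
\[
\phi=(\log|\Pi_0|,\log|\Pi_1|,\log|\Pi_2|)\in\R^3/\R(1,1,1).
\]
It vanishes at the unit disc. On the edge above a cluster of roots of class $\alpha$, its slope is $(\alpha_0,\alpha_1,\alpha_2)$.

Multiply the equations defining the $s_i$ over the cluster. The internal factors cancel up to sign, so $\prod x_g^{\alpha_g}$ reduces to $\pm1$ on this edge. Taking norms, $\phi$ is parallel to its slope there. By the hypothesis on $\bar s$, the slope is nonzero.

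Suppose that some cluster has two colors. Among such clusters, choose one whose smallest disc maximizes $\|\phi\|$. The maximum is positive, as one sees from a whole residue class. At this vertex, the outgoing slopes are parallel to $\phi$ and add up to zero. So $\|\phi\|$ increases along some edge. By maximality, that edge leads down to a cluster of a single color $g$, on whose disc $x_g$ reduces to $-1$.

All slopes at the vertex are parallel to that of $[g]$. So the reduction of $x_g$ at the vertex has no zero or pole, and $x_g$ reduces to $-1$ on the upward edge as well. The class of the chosen cluster is $\alpha'+j[g]$, where $\alpha'\neq0$ has equal block sums. We get $\bar s^{\alpha'}=\pm1$, a contradiction.
\end{proof}

\begin{prop}\label{prop:bethe}
Over $QH_\tau\otimes_\Lambda\KK[c^{\pm1}]$, the polynomials $P_g(t)$ are pairwise comaximal, and $P_g$ divides $\Pi_{a(g)+1}+s^{[g]}\Pi_{a(g)-1}$.
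\end{prop}

\begin{proof}
Extend $\Tr$ to all polynomials by Lemma \ref{lem:trace}, and let $\mathfrak a$ be its radical. Consider the graph of the rational map $\sigma\mapsto(s_i)$. Let $\sum f_\bb(\sigma)\prod s_i^{b_i}$ vanish on it. By Lemma \ref{lem:flow} and a shift of the summation index, its specialization at $s_i=s^{[g(i)]}$ lies in $\mathfrak a$.

So every point of the zero set of $\mathfrak a$ is a specialization of a point of the graph. Lemma \ref{lem:tree} applies, by the choice of $\xi$. The resultants of the $P_g$ are therefore invertible modulo $\mathfrak a$.

Let $f$ be a coefficient of the remainder of $\Pi_{a(g)+1}+s^{[g]}\Pi_{a(g)-1}$ modulo $P_g$. By Cramer's rule, $\Delta f$ is a polynomial combination of the values of this polynomial at the roots of $P_g$. In Lemma \ref{lem:trace}, even without the factor $\Delta^2$, multiples of these values give telescoping sums. So $f\in\mathfrak a$.
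\end{proof}

\section{Colored partitions and the Cox ring}\label{sec:part}

\subsection{Twenty-seven series}
We first treat the $P_g$ as variables, and fix a valuation of $c$. A choice of the $|P_g|$ defines a Gauss norm on Laurent series. If $\alpha$ has equal block sums, then $x^\alpha=s^\alpha$ is a constant, independent of $m$, of valuation $-\theta_B(\alpha)$.

Let $\ell$ be the arrow $g_0\to g_0+\sg_k$, which we say has type $k$. Give the box $(i,j)\in\Z_{\ge0}^2$ the color $g_0+i\sg_{k+1}+j\sg_{k+2}$. Let $\alpha(\lambda)$ count the colors in a partition $\lambda$. With $Y_g=P_{g+\sg_k}/P_g$, we define
\begin{equation}\label{eq:X}
X^\circ_\ell=Y_{g_0}\sum_\lambda x^{\alpha(\lambda)}
=\sum_\lambda s^{\alpha(\lambda)}\prod_{\text{addable}}Y_g\prod_{\text{removable}}Y_{g-\sg_k}^{-1},
\end{equation}
where $g$ is the color of the box. The two sums agree, because adding a box of color $g$ multiplies the summand of the second by $x_g$.

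A denominator $P_g$ comes only from an addable or removable box of color $g$, and these boxes can be added or removed independently. Thus
\begin{equation}\label{eq:reg}
X^\circ_\ell=\sum(\text{monomial with no denominator }P_g)\cdot\Big(\frac{1+x_g}{P_g}\Big)^{j}
\end{equation}
for each $g$.

Put $P^{[\alpha]}=\prod_gP_g^{-\chi(\alpha,[g])}$, $A_D=P^{[(D,0)]}$ and $b=P^{[\delta]}=\Pi_1^2/\Pi_0\Pi_2$. By Serre duality,
\begin{equation}\label{eq:serre}
x^\alpha=s^\alpha P^{[\alpha\otimes K^{-1}]}/P^{[\alpha]} .
\end{equation}
The sheaves $\mathcal G_j=L_{g_0}^{-1}|_{D_k}\otimes K_X^{m-j}$ have degree $1$ and $\chi(\mathcal G_j,\mathcal G_j)=1$. Their first Chern class is therefore a line, which we also call $\ell$.

This identifies the $27$ arrows with the $27$ lines. The $45$ triangles are the $27$ oriented $3$-cycles and the $18$ perfect matchings between blocks. In each triangle, the three types are all equal or all distinct. Each line lies in two triangles of the first kind and three of the second.

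\subsection{Theta asymptotics}
Let $V_+$ be the average of $\val x_g$ over block $0$, and let $-V_-$ be the average over block $2$. Put $\vartheta(y)=\sum_{j\in\Z}q^{j(j-1)/2}y^j$.

\begin{lem}\label{lem:theta}
We have $\val x^{\alpha(\lambda)}\ge|\lambda|/9-O(\sqrt{|\lambda|})$, so $X^\circ_\ell$ converges for every Gauss norm. A constant multiple $X_\ell$ of $X_\ell^\circ$ satisfies
\[
\big|X_\ell-A_\ell\,\vartheta(\rho(\ell)b)\big|=o\big(|A_\ell\,\vartheta(\rho(\ell)b)|\big)\quad\text{as }\min(V_+,V_-)\to\infty,
\]
uniformly in $m$.
\end{lem}

\begin{proof}
Group the antidiagonals into \emph{layers} of three, in blocks $0,1,2$. The first layer may begin with empty antidiagonals, which count as full. From one antidiagonal to the next, the number of boxes of $\lambda$ grows by at most one, and only if both are full. Each run of boxes not touching an axis loses at least one box.

Along a run, the colors cycle through a block. So a layer containing $N_0,N_1,N_2$ boxes of $\lambda$ contributes the valuation
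\[
\tfrac13N_1+(N_0-N_1)V_++(N_1-N_2)V_-+O(1+|N_0-N_1|+|N_1-N_2|).
\]
This gives the first claim.

Now let $V_\pm$ be large, and let $f_j$ be the contribution of the full layer number $j$. Apart from full layers, there are three cases.
\begin{itemize}
\item The first antidiagonal is full. The contribution is at least $f_j+\frac12\min V_\pm$.
\item It is not full, and the $N_i$ are not all equal. The contribution is at least $\frac12\min V_\pm$.
\item It is not full, and the $N_i$ are equal. The layer is a union of strips of three boxes, stacked along the axes. A strip has the class of a skyscraper sheaf at an orbifold point, so its valuation is positive.
\end{itemize}
The minimal total valuation is thus $\sum_j\min(0,f_j)$. A partition within a bounded amount of this minimum is a long staircase of full layers, with a bounded partition made of strips at each end. The colors of these strips do not depend on the staircase. Summing over them gives a unit $\eta_\ell\in R$, independent of $m$.

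For $j\geq 1$, the full layer number $j$ has class $[\mathcal G_j]$. The staircase formed by the layers $0,\dots,j-1$ contributes a multiple of $P^{[\mathcal G_j]}$. This is a direct check for $j=1$, and follows in general from \eqref{eq:serre}. If $[\mathcal G_j]=(\ell,i)$, the ratio of consecutive staircases is $x^{(\ell,i)}=\rho(\ell)q^ib$. Let $\lambda_\ell$ be the staircase with $i=0$. Then $X_\ell=X_\ell^\circ/\eta_\ell s^{\alpha(\lambda_\ell)}$ is as required.
\end{proof}

\subsection{Relations}
Let $\sx_\ell$ be the equation of the line $\ell\subset S^\vee$ which restricts to $\vartheta(\rho(\ell)y)$ on $E$. The $\sx_\ell$ generate the Cox ring, and the relations are generated by quadrics in the $27$ conic classes \cite{BP,LV}.

\begin{prop}\label{prop:cox}
The $X_\ell$ satisfy the relations of the Cox ring of $S^\vee$. After rescaling $\sF$ by a constant independent of $m$, we have $\sF(X)=c$.
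\end{prop}

\begin{proof}
Let $\Phi$ be a linear combination of products $X_\ell X_{\ell'}X_{\ell''}$ over triangles, such that the same combination of theta functions vanishes. It is an entire function on the torus with coordinates $(\Pi_0:\Pi_1:\Pi_2)$. We claim that it is constant.

Move the $\log|P_g|$ with time $y$, starting from large $V_\pm$, at speeds $a(g)$. Then $\log|x_g|$ has speed $3,-6,3$ on the three blocks. Whenever $|x_g|$ reaches $1$ for $g$ in the slowest block, raise the speed of $\log|P_g|$ by $3$. Near this moment, $\log|P_g|$ is convex and $\log|(1+x_g)/P_g|$ is linear. By \eqref{eq:reg}, both $\log|X_\ell|$ and $\log|\Phi|$ are convex in $y$.

After three such moments, we are in the initial situation with the blocks permuted cyclically, and $V_++V_-$ has grown by $1/3$. So the path is a spiral whose convex hull is the whole plane. Lemma \ref{lem:theta} applies near the middle of every third stage. There $\log|X_\ell|$ has slope $1$, so by convexity it is eventually linear of slope $1$.

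It follows that $\log|\Phi|-3y\to-\infty$ along these middle points. By convexity, all slopes of $\log|\Phi|$ are less than $3$. Near the middle points they lie in $3\Z$, so all slopes are at most $0$. Thus $\Phi$ is bounded on the spiral, hence on the torus, and is constant.

For a quadratic relation in the class $-K-\ell$, apply the claim to its product with $X_\ell$. Since $X_\ell$ is not a monomial, it is not invertible, and so the relation holds.

The claim also shows that $\sF(X)$ is constant. If it were zero, the ratios of triangle products would have transcendence degree at most $1$. But by \eqref{eq:simplex} there is a Gauss norm with all $|x_g|<1$. For this norm, three triangle products have leading terms proportional to $1$, $\Pi_1/\Pi_0$ and $\Pi_2/\Pi_1$. So $\sF(X)\ne0$.

Finally, ratios of triangle products are functions of the $x_g$ which do not depend on $m$. Indeed, they are normalized by their limits, which are elliptic functions of $b$, and changing $m$ multiplies $b$ by a power of $q$. Take a $3$-cycle of type $k$, with $g_0$ in block $0$. Its three staircases of $j$ layers together count the monomials of degrees $3j-3$, $3j-2$ and $3j-1$. Their total class is $[L_{g_0}^{-1}\otimes K_X^{m-j+1}]$. So the sum of the three $\alpha(\lambda_\ell)$ is a rank one class independent of $m$, and $\sF(X)$ is a fixed multiple of $c$.
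\end{proof}

\subsection{Substitution of the Chern polynomials}
We now substitute the polynomials $P_g(t)\in QH_\tau[t]$ and expand at $t=\infty$. Put $\Xi=\partial_t\log P^{[\cO]}$.

\begin{prop}\label{prop:poly}
Fix $N$ and let $m\gg0$.
\begin{enumerate}
\item The series $X_\ell(t)$ has coefficients in $Q^{-C}QH_\tau$ and no negative powers of $t$. It is congruent to $A_\ell\vartheta(\rho(\ell)b)$ modulo $Q^N$.
\item For meeting lines $\ell,\ell'$, there are Laurent polynomials $w_\alpha$ over $Q^{-C}R$, indexed by a fixed basis of the rank zero classes, such that
\begin{equation}\label{eq:W}
X_\ell X_{\ell'}\,\Xi+A_{\ell+\ell'}\sum_\alpha w_\alpha(b)\,\partial_t\log P^{[\alpha]}
\end{equation}
has no negative powers of $t$ modulo $Q^N$.
\end{enumerate}
\end{prop}

\begin{proof}
For $|P_g|=1$ and $\val c=\nu_\pm$, both $V_+$ and $V_-$ tend to infinity with $m$. So Lemma \ref{lem:theta} gives the bound and the congruence in (1).

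By Proposition \ref{prop:bethe}, each term of \eqref{eq:X} has a partial fraction decomposition, with one polar part for each $P_g$. Taking a polar part costs a power $Q^{-O(\sqrt{|\lambda|})}$, since $\lambda$ has $O(\sqrt{|\lambda|})$ corners. So the polar parts can be summed in any order. They vanish by \eqref{eq:reg} and Proposition \ref{prop:bethe}.

For (2), take $\epsilon_1+\epsilon_2+\epsilon_3=0$. In \eqref{eq:X}, replace the factor $Y_g$ at position $(i,j)$ by
\[
P_{g+\sg_k}(t'+\epsilon_k)/P_g(t'),\qquad t'=t+i\epsilon_{k+1}+j\epsilon_{k+2}.
\]
The factor of a removable box $(i,j)$ is placed at $(i+1,j+1)$. To first order in $\epsilon$, adding a box of color $g$ now multiplies the summand by $x_g(t')(1+\zeta_g)$, where
\[
\zeta_g=-\sum_k\epsilon_k\,\partial_t\log(P_{g-\sg_k}P_{g+\sg_k})
\]
does not depend on $\ell$. Group the terms as in \eqref{eq:reg}. The first order variation of $X_\ell$ then has the same polar part along $P_g$ as $\zeta_g\partial_gX_\ell$, where $\partial_gx^\alpha=\alpha_gx^\alpha$.

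Let $W$ be the first order variation of a quadratic relation $\sum\kappa_iX_{\ell_i}X_{\ell_i'}=0$. By the choice of $\xi$, there is a continuous derivation of $\KK$ acting on the constants $x^\alpha=s^\alpha$ as $\partial_g$ does. Differentiating the relation shows that $\sum\kappa_i\partial_g(X_{\ell_i}X_{\ell_i'})$ is a combination of the $X_{\ell_i}X_{\ell_i'}$. So $W$ has no polar part.

In the variation of a series of type $k$, each term is multiplied by a combination of the $\partial_t\log P_g$ whose coefficients add up to $\epsilon_k$. Combinations with sum zero are spanned by the $\partial_t\log P^{[\alpha]}$ with $\rk\alpha=0$.

A conic class contains, for some $k$, two pairs of lines of type $(k,k)$ and three of type $(k+1,k+2)$. Take a relation expressing a pair of the first kind in terms of two of the second, and take $\epsilon_k\neq0$. The sums of coefficients for the two kinds are $2\epsilon_k$ and $-\epsilon_k$. Hence the coefficient of $\Xi$ in $W$ is a fixed nonzero multiple of the first pair. By the proof of Lemma \ref{lem:theta}, the other terms have the form \eqref{eq:W} modulo $Q^N$. The two pairs of type $(k,k)$ span the pencil, so (2) follows for all pairs.
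\end{proof}

\section{Conclusion of the proofs}\label{sec:end}

\subsection{The limit $m\to\infty$}

\begin{prop}\label{prop:limit}
There are homogeneous polynomials $Z_\ell\in QH(M)[t]$ of degree $\beta\cdot\ell$, which satisfy the Cox relations and $\sF(Z)=c$. There are also homogeneous monic Laurent series $P^{[\alpha]}(t)$ over $QH(M)/(c)$, multiplicative in $\alpha$, whose coefficients generate $QH(M)/(c)$. Modulo $c$, we have $Z_\ell=A_\ell\vartheta(\rho(\ell)b)$, and for suitable $w_\alpha$ the series \eqref{eq:W}, with $Z$ in place of $X$, have no negative powers of $t$.
\end{prop}

\begin{proof}
Let $c_0$ be the element $u$ for one fixed value of $m$. All Novikov monomials of $M$ lie in $R[c_0]$. Given $N$, we have $v\in Q^NR[c_0^{\pm1}]$ for $m\gg0$. By Lemma \ref{lem:mirror}, the product of $QH_\tau$ then agrees modulo $Q^N$ with the small quantum product, except that $c$ is multiplied by a unit congruent to $1$. We remove this unit by a grading automorphism of $H^*(M)\otimes R$.

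Since $\beta\cdot\ell<w$, the coefficients of $X_\ell(t)$ do not involve $u$. Dropping the terms divisible by $v$ leaves a polynomial of degree $\beta\cdot\ell$ over $H^*(M)\otimes Q^{-C}R$. Reducing the $P^{[\alpha]}$ modulo $(u,v)$ gives series over $H^*(M)\otimes R/Q^N$. Their classical limits are the Chern polynomials of $-R\operatorname{Hom}(\alpha,-)$ applied to the universal sheaf.

The identities in the statement, together with these classical limits, form a finite system of polynomial equations over $R$ which does not depend on $m$. By Propositions \ref{prop:cox} and \ref{prop:poly}, it has a solution modulo every power of $Q$. By Greenberg's theorem \cite{Gre}, it has a solution. Generation follows from the classical limits by Nakayama's lemma.
\end{proof}

\subsection{The closed embedding}
In the spectrum of the Cox ring, the locus $\sF\ne0$ is the universal torsor over $S^\vee\setminus E$. The leading coefficients $\vartheta(\rho(\ell))$ of the $Z_\ell$ are nonzero and form a lift of $p$. So over $QH(M)[c^{-1}]$, the $Z_\ell$ define a map $\PP^1\to S^\vee$ of class $\beta$ with maximal contact at $p$. This gives the homomorphism of Theorem \ref{thm:main}.

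Conversely, any such map lifts uniquely to polynomials with these leading coefficients. So $\widetilde T$ is the scheme of these polynomials modulo translations of $t$. Thus Theorem \ref{thm:main} implies Corollary \ref{cor:pres}. After translating $t$, the image $\mathcal S$ of $\cO(\widetilde T)$ is generated by $c^{\pm1}$ and the coefficients of the $Z_\ell$. We show that it is everything.

Work first modulo $c$. Choose a conic class whose pencil is unramified on $E$ at $p$. The ratio of two products $Z_\ell Z_{\ell'}$ in this class is an elliptic function of $b$, which we can invert formally at $b=1$. So the coefficients of $b$, and then of $A_\ell=Z_\ell/\vartheta(\rho(\ell)b)$, are polynomials in those of the $Z_\ell$. The same holds for every $P^{[\alpha]}$ of rank zero.

Write $\Xi=\sum\Xi_it^{-i-1}$. Conic classes have degree at most $w$ on $\beta$, so \eqref{eq:W} expresses the $\Xi_i$ with $i\ge w$ through the earlier ones. Hence $QH(M)$ is generated by $c$, the coefficients of the $Z_\ell$, and $\Xi_1,\dots,\Xi_{w-1}$. Here we use that $QH(M)$ and $QH(M)/(c)$ agree in degrees less than $w$.

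Consider the $\mathcal S$-linear map $t^i\mapsto\Xi_i$ from polynomials of degree less than $w$ to $QH(M)[c^{-1}]/\mathcal S$. By \eqref{eq:W}, it kills the multiples of $Z_\ell Z_{\ell'}$ whenever $\ell$ and $\ell'$ meet. If two lines are disjoint, their polynomials are comaximal in $\mathcal S[t]$. Their multiples of degree less than $j$ then span all polynomials of degree less than $j$, as soon as $j$ is at least the sum of their degrees.

Choose a blow-down to $\PP^2$ with $\beta=d\se_0-\sum a_i\se_i$, where $a_1\ge\dots\ge a_6\ge0$ and $d\ge a_1+a_2+a_3$. Let $\ell_{ij}=\se_0-\se_i-\se_j$. The line $\ell_{12}$ meets the disjoint lines $\se_1$ and $\se_2$, and
\[
\beta\cdot(\ell_{12}+\se_1+\se_2)=d\le w .
\]
So our map kills all multiples of $Z_{\ell_{12}}$, and likewise of $Z_{\ell_{13}}$. These two lines are disjoint, and
\[
\beta\cdot(\ell_{12}+\ell_{13})=2d-2a_1-a_2-a_3\le w .
\]
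So the map is zero, and $\Xi_i\in\mathcal S$ for $i<w$. This proves the surjectivity.

\subsection{The case of a primitive class}
Over $\KK[c^{\pm1}]$, the two algebras are locally free of ranks $w\cdot\operatorname{length}T$ and $e(M)$. Let $\beta$ be primitive.

There are $w^2$ possible contact points on $E$. By the choice of $\xi$, none of them carries a maximal contact curve of smaller class. So the space of genus zero relative stable maps is the disjoint union of the finite schemes $T$ attached to these points, and its virtual degree is its length. Since $\Pic S/\Z\beta$ is torsion-free, the triples $(S^\vee,E,p)$ form a connected family. So all points contribute equally.

The local-relative correspondence \cite{GGR} now gives
\[
w^2\operatorname{length}T=(-1)^{w-1}w\,N^{K_S}_{0,\beta},
\]
where $N^{K_S}_{0,\beta}$ is the genus zero local invariant. For primitive $\beta$, Katz's formula states that $N^{K_S}_{0,\beta}=(-1)^{w-1}e(M)$. See \cite{Kat}, \cite[\S6]{Toda} and \cite[Appendix A]{CMT} for this formula, and \cite{JS,Yuan} for the independence of $H$ and $\chi$. The two ranks are therefore equal, and Theorem \ref{thm:main} is proved.

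\subsection{Semisimplicity}
We prove Theorem \ref{thm:ss}. If $\beta\cdot\ell=1$, then $\beta$ is primitive, so it suffices to show that $T$ is reduced.

Contract $\ell$ in $S^\vee$. The curves of $T$ become curves with contact orders $w$ and $1$ along $E$. Keep the contracted pair fixed and let $p$ vary. For general $p$, each such curve has a first order deformation which moves $p$. This is a non-torsion section of its logarithmic normal sheaf, which has degree $0$. That sheaf is therefore $\cO$, and there is no first order deformation fixing $p$.

So $T$ is reduced after multiplying $p$ by a general $\eta\in\C^*$. This replaces $\xi$ by another character, whose values on a basis are still algebraically independent if $\eta$ is very general. The two characters are conjugate under an automorphism of $\C$. Hence $T$ itself is reduced. \qed

\begin{thebibliography}{BFGW}
\bibitem[AB]{AB} H. Arg\"uz, P. Bousseau, \emph{The flow tree formula for Donaldson--Thomas invariants of quivers with potentials}, Compos. Math. 158 (2022).
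\bibitem[ABCH]{ABCH} D. Arcara, A. Bertram, I. Coskun, J. Huizenga, \emph{The minimal model program for the Hilbert scheme of points on $\PP^2$ and Bridgeland stability}, Adv. Math. 235 (2013).
\bibitem[BDLP]{BDLP} P. Bousseau, P. Descombes, B. Le Floch, B. Pioline, \emph{BPS dendroscopy on local $\PP^2$}, arXiv:2210.10712.
\bibitem[BFGW]{BFGW} P. Bousseau, H. Fan, S. Guo, L. Wu, \emph{Holomorphic anomaly equation for $(\PP^2,E)$ and the Nekrasov--Shatashvili limit of local $\PP^2$}, arXiv:2001.05347.
\bibitem[BMP]{BMP} G. Beaujard, J. Manschot, B. Pioline, \emph{Vafa--Witten invariants from exceptional collections}, Comm. Math. Phys. 385 (2021).
\bibitem[Bou]{Bou} P. Bousseau, \emph{A proof of N. Takahashi's conjecture for $(\PP^2,E)$ and a refined sheaves/Gromov--Witten correspondence}, Duke Math. J. 172 (2023).
\bibitem[BP]{BP} V. Batyrev, O. Popov, \emph{The Cox ring of a del Pezzo surface}, Progr. Math. 226 (2004).
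\bibitem[BPZ]{BPZ} F. Benini, D. Park, P. Zhao, \emph{Cluster algebras from dualities of 2d $\mathcal N=(2,2)$ quiver gauge theories}, Comm. Math. Phys. 340 (2015).
\bibitem[CGKT]{CGKT} J. Choi, M. van Garrel, S. Katz, N. Takahashi, \emph{Log BPS numbers of log Calabi--Yau surfaces}, Trans. Amer. Math. Soc. 374 (2021).
\bibitem[CKM]{CKM} I. Ciocan-Fontanine, B. Kim, D. Maulik, \emph{Stable quasimaps to GIT quotients}, J. Geom. Phys. 75 (2014).
\bibitem[CMT]{CMT} Y. Cao, D. Maulik, Y. Toda, \emph{Genus zero Gopakumar--Vafa type invariants for Calabi--Yau 4-folds}, Adv. Math. 338 (2018).
\bibitem[CS]{CS} J. Conway, N. Sloane, \emph{The cell structures of certain lattices}, in Miscellanea Mathematica, Springer (1991).
\bibitem[GGR]{GGR} M. van Garrel, T. Graber, H. Ruddat, \emph{Local Gromov--Witten invariants are log invariants}, Adv. Math. 350 (2019).
\bibitem[Giv]{Giv} A. Givental, \emph{Symplectic geometry of Frobenius structures}, in Frobenius Manifolds, Vieweg (2004).
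\bibitem[GK]{GK} V. Guillemin, J. Kalkman, \emph{The Jeffrey--Kirwan localization theorem and residue operations in equivariant cohomology}, J. Reine Angew. Math. 470 (1996).
\bibitem[Gre]{Gre} M. Greenberg, \emph{Rational points in Henselian discrete valuation rings}, Publ. Math. IH\'ES 31 (1966).
\bibitem[JR]{JR} N. Joshi, P. Roffelsen, \emph{On the monodromy manifold of $q$-Painlev\'e VI and its Riemann--Hilbert problem}, arXiv:2202.10597.
\bibitem[JS]{JS} D. Joyce, Y. Song, \emph{A theory of generalized Donaldson--Thomas invariants}, arXiv:0810.5645.
\bibitem[Kat]{Kat} S. Katz, \emph{Genus zero Gopakumar--Vafa invariants of contractible curves}, J. Differential Geom. 79 (2008).
\bibitem[KL]{KL} Y.-H. Kiem, J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).
\bibitem[KO]{KO} B. Kim, J. Oh, \emph{Localized Chern characters for 2-periodic complexes}, arXiv:1804.03774.
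\bibitem[LV]{LV} A. Laface, M. Velasco, \emph{Picard-graded Betti numbers and the defining ideals of Cox rings}, J. Algebra 322 (2009).
\bibitem[LZ]{LZ} C. Li, X. Zhao, \emph{Birational models of moduli spaces of coherent sheaves on the projective plane}, Geom. Topol. 23 (2019).
\bibitem[Mar]{Mar} E. Markman, \emph{Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces}, Adv. Math. 208 (2007).
\bibitem[Nek]{Nek} N. Nekrasov, \emph{BPS/CFT correspondence: non-perturbative Dyson--Schwinger equations and $qq$-characters}, JHEP (2016).
\bibitem[Nes]{Nes} D. Nesterov, \emph{Quasimaps to moduli spaces of sheaves}, Forum Math. Pi 13 (2025).
\bibitem[NY]{NY} H. Nakajima, K. Yoshioka, \emph{Perverse coherent sheaves on blow-up II}, J. Algebraic Geom. 20 (2011).
\bibitem[Ont]{Ont} R. Ontani, \emph{A Vafa--Intriligator formula for semi-positive quotients of linear spaces}, arXiv:2505.17845.
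\bibitem[PSZ]{PSZ} P. Pushkar, A. Smirnov, A. Zeitlin, \emph{Baxter $Q$-operator from quantum $K$-theory}, Adv. Math. 360 (2020).
\bibitem[RS]{RS} J.-P. Ramis, J. Sauloy, \emph{Geometry of the space of monodromy data}, arXiv:2301.04083.
\bibitem[Sim]{Sim} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).
\bibitem[SV]{SV} A. Szenes, M. Vergne, \emph{Toric reduction and a conjecture of Batyrev and Materov}, Invent. Math. 158 (2004).
\bibitem[Tod]{Toda} Y. Toda, \emph{Stability conditions and curve counting invariants on Calabi--Yau 3-folds}, Kyoto J. Math. 52 (2012).
\bibitem[Web]{Webb} R. Webb, \emph{The abelian-nonabelian correspondence for $I$-functions}, arXiv:1804.07786.
\bibitem[Yua]{Yuan} Y. Yuan, \emph{Sheaves on non-reduced curves in a projective surface}, Sci. China Math. 66 (2023).
\bibitem[Zho]{Zhou} Y. Zhou, \emph{Quasimap wall-crossing for GIT quotients}, arXiv:1911.02745.
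\end{thebibliography}

\end{document}
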